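\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
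\DeclareMathOperator{\Av}{Av}

\title[The CCM model in infinite volume]{The continuum Calogero--Moser model in infinite volume: well-posedness, Gibbs states, and mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing continuum Calogero--Moser model on the line is globally well-posed for all spatially stationary random data of Hardy class with finite mass density. No decay, smallness, or regularity beyond the critical space $L^2_{\rm loc}$ is assumed. This covers quasi-periodic data with arbitrary frequencies.

We then show that the Gibbs measures attached to the symplectic form of Killip, Marsden, and Vi\c{s}an have nontrivial thermodynamic limit points. The flow preserves each of them and is mixing in almost every pure phase.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The defocusing continuum Calogero--Moser model
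\begin{equation}\label{CCM}\tag{CCM}
iq_t=-q_{xx}-2iq\,\partial_xC_+(|q|^2)
\end{equation}
was introduced by Pelinovsky \cite{Pel}; its focusing counterpart is studied in \cite{ABW,GL}. Here $C_+$ is the Cauchy--Szeg\H{o} projection, and we consider chiral solutions, namely those that extend holomorphically to the upper half-plane $\C_+$. The equation is mass-critical. It is globally well-posed in the Hardy space $L^2_+$, both on the circle \cite{B1} and on the line \cite{KLV}.

Killip, Marsden, and Vi\c{s}an \cite{KMV} showed that $L^2_+$ carries the symplectic form
\begin{equation}\label{omega}
\omega_q(f,g)=\Re\int \bar f\cdot i\,(g+i\theta_gq)\,dx ,\qquad \theta_g=2\tilde\partial^{-1}\Re(\bar qg),
\end{equation}
and that the model is Hamiltonian with respect to it. (On the circle, $\tilde\partial^{-1}$ removes the mean and takes the primitive of mean zero.) They name the Gibbs state and its invariance as a purpose of this construction, and point to infinite volume as well as finite volume. This paper treats infinite volume. That is the only setting in which equilibrium can be approached, since on the circle every solution is almost periodic in time \cite{B2}.

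The first obstacle is to define the dynamics. A thermal field is rough and has infinite mass, while the nonlinearity is nonlocal and contains a derivative. The results on the line known to us require decay, periodicity, or a constant modulus at infinity; for the last of these, see \cite{Chen}. We will construct the flow for \emph{every} stationary random field of finite variance.

Our phase space is
\[
\Hc:=(x+i)L^2_+(\R),\qquad \|q\|_\Hc^2:=\frac1\pi\int\frac{|q(x)|^2}{1+x^2}\,dx .
\]
For functions in $\Hc$, we read \eqref{CCM} at points $z\in\C_+$:
\begin{equation}\label{CCMz}
\partial_tq=iq''-2q\,C_+'(|q|^2),\qquad C_+'F(z):=\frac1{2\pi i}\int\frac{F(x)}{(x-z)^2}\,dx .
\end{equation}
A \emph{solution} is an element of $L^2_{\rm loc}(\R;\Hc)$ that is continuous on $\R\times\C_+$ and obeys the time-integrated form of \eqref{CCMz}. Let $\Sf$ be the set of translation-invariant probability measures on $\Hc$ with finite \emph{mass density}
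\[
\varrho(\mu):=\int\|q\|_\Hc^2\,d\mu=\int\!\!\int_0^1|q(x)|^2\,dx\,d\mu ,
\]
equipped with the quadratic Wasserstein metric.

\begin{theorem}[Well-posedness]\label{T:GWP}
There are Borel maps $\Phi_t$, defined on subsets of $\Hc$ and commuting with translations and phase rotations, with the following properties. Let $q$ be any random variable with law in $\Sf$.

{\upshape(i)} For all $s,t\in\R$, almost surely, $\Phi_t(q)$ is defined and $\Phi_s(\Phi_t(q))=\Phi_{s+t}(q)$. The mass density is conserved. The curve $t\mapsto\Phi_t(q)$ is continuous in $L^2(d\PP;\Hc)$ and has a version that is almost surely a solution of \eqref{CCMz} with initial data $q$.

{\upshape(ii)} If $q_n\to q$ in $L^2(d\PP;\Hc)$ and the $q_n$ have laws in $\Sf$, then $\Phi_t(q_n)\to\Phi_t(q)$ in $L^2(d\PP;\Hc)$, locally uniformly in $t$. The orbit of a precompact subset of $\Sf$ is precompact.

{\upshape(iii)} If smooth periodic solutions $q_n$, of any periods, satisfy $q_n(0)\to q_0$ in $\Hc$ and $\sup_n\|q_n(t)\|_\Hc<\infty$, then $q_n(t)\to\Phi_t(q_0)$ locally uniformly on $\C_+$.
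\end{theorem}

Laws of smooth periodic functions are dense in $\Sf$. Thus $\Phi_t$ is the unique continuous extension of the classical flow, which is also the notion of uniqueness in \cite{B1,KLV}.

As an example, take any $\alpha\in\R^d$ and any $Q\in L^2(\T^d)$ with spectrum in $\{k\cdot\alpha\geq0\}$, and let $q(x)=Q(\theta+\alpha x)$ with $\theta$ uniformly distributed. As $\Phi_t$ commutes with translations, the solution retains this form. So \eqref{CCM} is globally well-posed in this subspace of $L^2(\T^d)$, with no condition on size or on the frequencies.

We turn to the Gibbs states. On $\T_\ell=\R/\ell\mathbb Z$, the Lax operator is $L=-i\partial_x+qC_+\bar q$. Let $\Mc_N$ be the set of potentials whose spectral gaps of index greater than $N$ are closed. These sets are invariant and their union is dense in $L^2_+(\T_\ell)$; we will see that each is a symplectic manifold of dimension $2N+2$. Fix $\beta>0$, $\varrho>0$, and $v\in\R$, and define probability measures on $\Mc_N$ by
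\begin{equation}\label{Gibbs}
d\mu_{\ell,N}=Z^{-1}e^{-\beta H}\,\delta\Bigl(\int_0^\ell|q|^2-\varrho\ell\Bigr)\,\omega^{N+1},\qquad H=\tfrac12\int_0^\ell|Lq|^2-v\,\bar qLq\,dx .
\end{equation}
The choice $v=0$ gives the Hamiltonian used on the line in \cite{KMV}. The choice $v=3\varrho$ gives their Hamiltonian on the torus, up to a constant.

\begin{definition}
A \emph{Gibbs state} is a limit in $\Sf$ of the measures $\mu_{\ell,N}$, taken along subsequences, in which first $N\to\infty$ and then $\ell\to\infty$. Its \emph{pure phases} are its ergodic components under spatial translation.
\end{definition}

\begin{theorem}[Invariance]\label{T:inv}
The family $\{\mu_{\ell,N}:\ell\geq2\pi,\ N\geq1\}$ is precompact in $\Sf$, so Gibbs states exist. Every Gibbs state is invariant under $\Phi_t$ and has mass density $\varrho$. It is carried by $H^s_{\rm loc}$ for all $s<\frac12$ and gives no weight to the nonzero constant functions.
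\end{theorem}

\begin{theorem}[Mixing]\label{T:mix}
Almost every pure phase $\mu_*$ of a Gibbs state is invariant under $\Phi_t$ and satisfies
\[
\lim_{|t|\to\infty}\int (F\circ\Phi_t)\,G\,d\mu_*=\int F\,d\mu_*\int G\,d\mu_*\qtq{for all}F,G\in L^2(\mu_*).
\]
\end{theorem}

We expect that there is one Gibbs state and that it has one pure phase, but we do not prove this. In particular, we do not exclude that $q\equiv0$ occurs as a pure phase. By Theorem~\ref{T:inv}, all of the mass is carried by nonconstant phases.

Invariant dynamics on the line were constructed for cubic NLS in \cite{Bou}, for KdV in \cite{KMuV}, and for mKdV in \cite{FKV}. Results on mixing in time are scarcer. We know of McKean's work on sinh-Gordon \cite{McK} and the recent preprint \cite{KdVmix}, which addresses the conjecture made in \cite{KMuV} for KdV with white noise data.

The proof of Theorem~\ref{T:GWP} rests on the explicit formulae of \cite{B1,KLV}, which descend from that of G\'erard \cite{Ger}. We recast them as a linear equation on the line that does not involve the period and whose solution is unique for any potential in $\Hc$. A conserved quantity then prevents loss of mass, both to high frequencies and to rare events.

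Mixing comes from Galilean symmetry. A boost of velocity $1/T$ on an interval of length $T^{1+\eps}$ barely changes the energy, yet it displaces the solution at time $T$ by a unit distance. Correlations at that time are therefore insensitive to translation. The idea that boosts force mixing goes back at least to Narnhofer and Thirring \cite{NT}, who considered quantum gases.

Here there is a serious difficulty: multiplication by $e^{i\phi(x)}$ destroys chirality. The form \eqref{omega} supplies a substitute, but its phase is random and nonlocal, being obtained by inverting the Lax operator at the edge of its spectrum. We show that this phase moves too slowly to affect correlations.

Section~\ref{S:2} fixes notation. Section~\ref{S:3} treats periodic solutions, and Section~\ref{S:4} proves Theorem~\ref{T:GWP}. The Gibbs states are built in Section~\ref{S:5}. Section~\ref{S:6} introduces local boosts and completes the proof of Theorem~\ref{T:inv}. Theorem~\ref{T:mix} is proved in Section~\ref{S:7}.

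\section{Notations}\label{S:2}

We write $D=-i\partial_x$ and $\tau_aq=q(\cdot+a)$. Inner products are linear in the second argument, and that of $L^2(\R)$ is denoted $\lan\cdot,\cdot\ran_\R$. On $\T_\ell$ we set
\[
h=\tfrac{2\pi}\ell,\qquad Sf=e^{ihx}f,\qquad \lan f,g\ran=\tfrac1\ell\int_0^\ell\bar fg\,dx,\qquad\|f\|^2=\lan f,f\ran .
\]
The norms $\|\cdot\|_{L^2}$ and $\|\cdot\|_{\dot H^{1/2}}$ are never normalized; for periodic functions they are taken over one period. The projections onto nonnegative and positive frequencies are $C_+$ and $C_>$. We write $\psi_+=C_>\psi$ and $T_\psi f=C_+(\psi f)$.

The Poisson integral at $z\in\C_+$ is denoted $\Pi_z$, and $F(z)$ means $\Pi_zF$. Thus $\|q\|_\Hc^2=\Pi_i|q|^2\simeq_z\Pi_z|q|^2$. We set
\[
k_z(x)=\tfrac{i}{2\pi}\tfrac1{x-\bar z}\qtq{and}\chi_R(x)=\tfrac{iR}{x+iR},
\]
so that $\lan k_z,f\ran_\R=f(z)$ for $f\in L^2_+(\R)$. For $F\in(x+i)L^1(\R)$, we define $C_+F$ by the Cauchy integral. Then
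\begin{equation}\label{comm}
C_+(\chi_RF)=\chi_RC_+F-\frac{\chi_R}{2\pi i}\int\frac{F(x)}{x+iR}\,dx .
\end{equation}
We recall from \cite[\S3]{KMV} the following consequence of Carleman's inequality:
\begin{equation}\label{Carleman}
\|C_+(\bar pf)\|_{L^2}\lesssim\|p\|_{L^2}\|f\|_{H^{1/2}}\qtq{for}p\in L^2_+(\R),\ f\in H^{1/2}_+(\R).
\end{equation}
For $\ell$-periodic $\theta$ and $z,z'\in\C_+$, Plancherel gives
\begin{equation}\label{Garsia}
\begin{aligned}
\int_0^\ell\Pi_{z+a}\bigl|\theta-\theta(z+a)\bigr|^2\,da&\leq2\Im z\,\|\theta\|_{\dot H^{1/2}}^2,\\
\int_0^\ell|\theta(z+a)-\theta(z'+a)|^2\,da&\leq2|z-z'|\,\|\theta\|_{\dot H^{1/2}}^2 .
\end{aligned}
\end{equation}

A subset of $\Sf$ is precompact if and only if it is tight and $\|q\|_\Hc^2$ is uniformly integrable. By Skorokhod's theorem, a convergent sequence in $\Sf$ can be realized by random variables that converge almost surely and in $L^2(d\PP;\Hc)$. A law in $\Sf$ is called \emph{periodic} if it is carried by $H^\infty_+(\T_\ell)$ for some $\ell$. Implicit constants may depend on $\beta,\varrho,v$. They do not depend on $\ell$ unless this is indicated.

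\section{Periodic solutions viewed on the line}\label{S:3}

Data $q\in H^\infty_+(\T_\ell)$ launch a global smooth solution $q(t)$; see \cite{B1}. We write $L$ and $L_t$ for the Lax operators of $q$ and $q(t)$. Directly from the definitions,
\begin{equation}\label{flat}
L^\flat:=L-q\lan q,\cdot\ran=D+qC_>\bar q=S(L+h)S^* .
\end{equation}
For a given time $t$, we also set $V_\theta=e^{-it(2\theta L+\theta^2)}$. Our first lemma is the structure behind the explicit formula of \cite{B1}.

\begin{lemma}\label{L:U}
Let $P=i\partial_x^2-2q(t)\partial_xC_+\overline{q(t)}$. The equation $\dot U=PU$, $U(0)=1$, defines unitary operators on $L^2_+(\T_\ell)$ that preserve $H^\infty_+$ and satisfy
\[
UL=L_tU,\qquad Uq=q(t),\qquad U1=1,\qquad U^*S^*U=V_hS^* .
\]
In particular, with $w=e^{ihz}$ and $\Rc=(1-wV_hS^*)^{-1}$,
\begin{equation}\label{explicit}
(UF)(z)=\lan1,\Rc F\ran\qtq{for all}F\in L^2_+(\T_\ell).
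\end{equation}
\end{lemma}

\begin{proof}
The operator $P+iL_t^2=q'C_+\bar q-qC_+\bar q'+i(qC_+\bar q)^2$ is anti-selfadjoint and bounded on each $H^k_+$. By \cite{B1}, it forms a Lax pair with $L_t$. If $\tilde U$ is its propagator, then $U=\tilde Ue^{-itL^2}$ is the desired operator and intertwines $L$ with $L_t$. The other identities follow from $Pq(t)=\dot q(t)$, $P1=0$, and $PS=S(P-ih(2L_t+h))$. Lastly, $F(z)=\lan1,(1-wS^*)^{-1}F\ran$.
\end{proof}

The same expression $D+qC_+\bar q$ defines a selfadjoint operator on $L^2_+(\R)$, which we still call $L$. This allows us to remove the period from \eqref{explicit}.

\begin{lemma}\label{L:ur}
There is a unitary $\Uc$ on $L^2_+(\R)$ with $\Uc L=L_t\Uc$ so that for all $z\in\C_+$, the functions
\[
u=u_z:=\Uc^*k_z\qtq{and}r=r_z:=\Uc^*\,\tfrac{q(t)-q(t,z)}{x-z}
\]
belong to $H^\infty_+(\R)$ and satisfy
\begin{equation}\label{ur}
(x-\bar z+2tL)u=\tfrac i{2\pi},\qquad (x-z+2tL)r=q-q(t,z).
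\end{equation}
Moreover,
\begin{equation}\label{ur pair}
\lan u,r\ran_\R=q'(t,z),\qquad\lan Lu,r\ran_\R=-\tfrac12\partial_tq(t,z),
\end{equation}
and, with constants depending only on $\Im z$ and with $m=(\Pi_z|q(t)|^2)^{1/2}$,
\begin{equation}\label{ur bound}
\|u\|_{L^2}\lesssim1,\qquad\|r\|_{L^2}\lesssim m,\qquad\|Lu\|_{L^2}\lesssim1+|q(t,z)|\,m .
\end{equation}
\end{lemma}

\begin{proof}
Every $F\in L^2_+(\R)$ has the form $F=\int_0^he^{i\theta x}F^\theta\,d\theta$ with $F^\theta\in L^2_+(\T_\ell)$, and $\|F\|_{L^2}^2=2\pi\int_0^h\|F^\theta\|^2d\theta$. On the fibers, $L$ acts as $L+\theta$. Let $\Uc$ act as $UV_\theta$, and define
\begin{equation}\label{fibers}
u^\theta=\tfrac1{2\pi}e^{-i\theta\bar z}V_\theta^{-1}\Rc^*1,\qquad r^\theta=ie^{-i\theta z}V_\theta^{-1}(\Rc-1)q .
\end{equation}
Integration by parts in $\theta$ gives
\[
xF=-i(SF^h-F^0)+\int_0^he^{i\theta x}\,i\partial_\theta F^\theta\,d\theta .
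\]
As $i\partial_\theta r^\theta=(z-2t(L+\theta))r^\theta$ and $r^h=iS^*\Rc q$, we obtain
\[
(x-z+2tL)r=SS^*\Rc q-(\Rc-1)q=q-\lan1,\Rc q\ran=q-q(t,z).
\]
In the same way, $(x-\bar z+2tL)u=\frac i{2\pi}(1-\bar wSV_h^{-1})\Rc^*1=\frac i{2\pi}$.

By Lemma~\ref{L:U}, the operator $\Uc$ carries \eqref{fibers} to the corresponding expressions for time zero and data $q(t)$. By \eqref{ur} at time zero, these are $k_z$ and $(q(t)-q(t,z))/(x-z)$. Thus \eqref{ur pair} and \eqref{ur bound} may be computed after applying $\Uc$. They then follow from $L_tk_z=Dk_z+\overline{q(t,z)}\,q(t)k_z$ and \eqref{CCMz}.
\end{proof}

To obtain compactness, we use the conserved quantity
\begin{equation}\label{K}
\Kc_\Lambda(q):=\bigl\lan q,\tfrac L{L+\Lambda}q\bigr\ran=\min_{p\in H^{1/2}_+}\Bigl\{\|q-p\|^2+\tfrac1\Lambda\|D^{1/2}p\|^2+\tfrac1\Lambda\|C_+(\bar qp)\|^2\Bigr\}.
\end{equation}
Quantities of this type express equicontinuity in \cite{KMV}. In the defocusing case they also control large amplitudes.

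\begin{lemma}\label{L:compact}
A family of periodic laws with bounded mass densities is precompact in $\Sf$ if and only if $\E\,\Kc_\Lambda\to0$ as $\Lambda\to\infty$, uniformly over the family. Consequently, the orbit of a precompact family of periodic laws is precompact.
\end{lemma}

\begin{proof}
We show that both conditions are equivalent to the uniform convergence
\begin{equation}\label{equi}
\lim_{y\downarrow0}\E\|q-e^{-yD}q\|^2=0\qtq{and}\lim_{A\to\infty}\E\|q1_{|q|>A}\|^2=0 .
\end{equation}
By stationarity, $\|\cdot\|^2$ may be replaced by $\Pi_i|\cdot|^2$ in these expectations. Both quantities are then $O(\|q\|_\Hc^2)$ and tend to zero uniformly on compact subsets of $\Hc$. So precompactness implies \eqref{equi}.

Conversely, the second limit makes $\|q\|_\Hc^2$ uniformly integrable. The first shows that $q$ is approximated in mean square by $1_{[-R,R]}e^{-yD}q$, the image of $q$ under a compact operator. This gives tightness.

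Next, take $p=C_+e^{-y|D|}(q1_{|q|\leq A})$ in \eqref{K}. As $C_+\bar qC_+=C_+\bar q$,
\[
\Kc_\Lambda\leq2\|q-e^{-yD}q\|^2+2\|q1_{|q|>A}\|^2+\Lambda^{-1}(y^{-1}+A^2)\|q\|^2 .
\]
Thus \eqref{equi} implies that $\E\,\Kc_\Lambda\to0$.

For the converse, let $p$ be the minimizer. Then $\|q-e^{-yD}q\|\leq(1+\sqrt{y\Lambda})\Kc_\Lambda^{1/2}$. Let $g\in L^2_+(\T_\ell)$ have real part $1_{|q|>A}$ and real mean, and put $b=g/(1+g)$. Then $|b|\leq1$, $\Re b\geq\frac121_{|q|>A}$, and $\|b\|\leq2\|q\|/A$. Hence
\[
\tfrac12\|q1_{|q|>A}\|^2\leq\Re\lan b,\bar q(q-p)\ran+\Re\lan b,C_+(\bar qp)\ran\leq\|q\|\,\Kc_\Lambda^{1/2}\bigl(1+2\sqrt\Lambda/A\bigr).
\]
Taking expectations yields \eqref{equi}.
\end{proof}

\section{Global well-posedness}\label{S:4}

The heart of Theorem~\ref{T:GWP} is the following deterministic statement.

\begin{proposition}\label{P:stab}
Let $q_n$ be smooth periodic solutions, of any periods. Suppose that $q_n(0)\to q$ in $\Hc$, $t_n\to t$, and $\sup_n\|q_n(t_n)\|_\Hc<\infty$. Then $q_n(t_n)$ converges locally uniformly on $\C_+$ to a limit that depends only on $(t,q)$.
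\end{proposition}

\begin{proof}
Fix $z\in\C_+$. By Montel's theorem, it suffices to identify any subsequential limit $c$ of $c_n=q_n(t_n,z)$. Below, $q_n$ stands for $q_n(0)$, $L_n$ for its Lax operator, and $u_n,r_n$ for the functions of Lemma~\ref{L:ur}.

By \eqref{ur bound}, the sequences $u_n$, $L_nu_n$, and $r_n$ are bounded in $L^2$. Hence so is
\[
\lan u_n,L_nu_n\ran_\R=\|D^{1/2}u_n\|_{L^2}^2+\|C_+(\bar q_nu_n)\|_{L^2}^2 .
\]
Along a subsequence, $u_n\rightharpoonup u$ in $H^{1/2}_+$ and $L_nu_n\rightharpoonup W$ in $L^2_+$. Also $C_+(\bar q_nu_n)\rightharpoonup C_+(\bar qu)$ in $L^2_+$, because the Cauchy integrals converge pointwise.

If $\psi\in H^{1/2}_+$, then $C_+(\bar q_n\chi_R\psi)\to C_+(\bar q\chi_R\psi)$ in $L^2$. This follows from \eqref{Carleman} with $p=\chi_R(q_n-q)$ and $f=\psi\chi_R/\bar\chi_R$. Therefore
\begin{equation}\label{weak}
\begin{gathered}
(x-\bar z)u+2tW=\tfrac i{2\pi},\\
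\lan\chi_R\psi,W\ran_\R=\lan D^{1/2}(\chi_R\psi),D^{1/2}u\ran_\R+\lan C_+(\bar q\chi_R\psi),C_+(\bar qu)\ran_\R .
\end{gathered}
\end{equation}

We claim that $u$ is determined by \eqref{weak} and the conditions $u\in H^{1/2}_+$ and $W,C_+(\bar qu)\in L^2_+$. Let $(\tilde u,\tilde W)$ be the difference of two solutions. Then $(x-\bar z)\tilde u=-2t\tilde W\in L^2$, so $\bar q\tilde u\in L^1$. By \eqref{comm},
\[
C_+(\bar q\chi_R\tilde u)=\chi_RC_+(\bar q\tilde u)+O_{L^2}(R^{-1/2}).
\]
Choosing $\psi=\tilde u$ and sending $R\to\infty$ shows that $\lan\tilde u,\tilde W\ran_\R$ is real. It follows that $0=\Im\lan\tilde u,(x-\bar z)\tilde u\ran_\R=\Im z\,\|\tilde u\|_{L^2}^2$, which proves the claim.

It remains to recover $c$ from $u$. By \eqref{ur},
\[
(x-z+2t_nL_n)(\chi_Rr_n)=\chi_R(q_n-c_n)+2t_n[L_n,\chi_R]r_n .
\]
The left side is orthogonal to $u_n$, by \eqref{ur} and because $\int\chi_Rr_n=0$. Using \eqref{comm} for the commutator, we find
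\[
c_n\lan u_n,\chi_R\ran_\R=\Bigl[1+O\bigl(\|\tfrac{q_n}{x+iR}\|_{L^2}\bigr)\Bigr]\lan u_n,\chi_Rq_n\ran_\R+O(R^{-1}).
\]
Now $u_n=k_z-2t_nL_nu_n/(x-\bar z)$, while $\frac{\chi_R}{x-z}=\frac{\chi_R(z)}{x-z}-\frac{\chi_R(z)}{x+iR}$ and $\frac1{x-z}\perp L^2_+$. Thus $\lan u_n,\chi_R\ran_\R=1+O(R^{-1/2})$. Sending $n\to\infty$ and then $R\to\infty$ gives
\[
c=\lim_{R\to\infty}\lan u,\chi_Rq\ran_\R . \qedhere
\]
\end{proof}

\begin{lemma}\label{L:dense}
Periodic laws are dense in $\Sf$.
\end{lemma}

\begin{proof}
Let $q$ have law $\mu\in\Sf$. Its spectral measure $\sigma$ is finite and supported in $[0,\infty)$. Let $p$ be the $\ell$-periodic function that agrees with $q$ on $[0,\ell)$. Then
\[
\E\|p-C_+p\|^2=\int\sum_{n<0}\frac{\sin^2(\ell\xi/2)}{(\ell\xi/2-\pi n)^2}\,d\sigma(\xi)\to0\qtq{as}\ell\to\infty,
\]
since the sum is at most one and tends to zero for each $\xi\geq0$. So there are Fourier truncations $p_\ell$ of $C_+p$ with $\E\|p-p_\ell\|^2\to0$.

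Let $a$ be uniform on $[0,\ell]$ and independent of $q$. Then $\tau_ap_\ell$ has a periodic law, $\tau_aq$ has law $\mu$, and $\E\|\tau_ap_\ell-\tau_aq\|_\Hc^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:GWP}]
Let $\Gamma_A\subset\R\times\Hc$ be the closure of the set of pairs $(t,q)$ with $q$ smooth and periodic and $\|q(t)\|_\Hc\leq A$. By Proposition~\ref{P:stab}, the solution map extends to a map $\Phi$ on $\bigcup_A\Gamma_A$. It is continuous on each $\Gamma_A$ for the topology of locally uniform convergence on $\C_+$. It inherits the symmetries and satisfies (iii).

Suppose that $q_n\to q$ almost surely and $t_n\to t$, and that
\begin{equation}\label{hyp}
\PP\{(t_n,q_n)\notin\Gamma_A\}\leq CA^{-2}\qtq{and}\text{the laws of $\Phi_{t_n}(q_n)$ are precompact in $\Sf$.}
\end{equation}
As $\Gamma_A$ is closed, the first bound passes to $(t,q)$. Continuity on $\Gamma_A$ then gives $\Phi_{t_n}(q_n)\to\Phi_t(q)$ in probability, locally uniformly on $\C_+$. On compact subsets of $\Hc$ this topology agrees with the norm topology. So precompactness upgrades the convergence to
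\begin{equation}\label{conv}
\Phi_{t_n}(q_n)\to\Phi_t(q)\qtq{in}L^2(d\PP;\Hc).
\end{equation}

If the $q_n$ have periodic laws that converge in $\Sf$, then \eqref{hyp} holds by conservation of mass and Lemma~\ref{L:compact}. In view of Lemma~\ref{L:dense}, this shows that for every law in $\Sf$, the map $\Phi_t$ is defined almost surely and conserves the mass density. Applying \eqref{conv} again, with data $q_n(t)\to\Phi_t(q)$, gives the group law.

Any precompact subset of $\Sf$ lies in the closure of a precompact family of periodic laws, so its orbit is precompact. Hence \eqref{hyp} holds for all convergent sequences in $\Sf$. This proves (ii) and continuity in time.

Finally, along a subsequence, the periodic approximations converge almost surely at time zero and in $L^2_{\rm loc}(\R;\Hc)$. For fixed $z$, we view \eqref{CCMz} as a linear differential equation for $q_n(t,z)$, with source $iq_n''$ and coefficient $-2C_+'(|q_n|^2)$. Both converge in $L^1_{\rm loc}(dt)$, locally uniformly in $z$. So $q_n(t,z)$ converges locally uniformly in $(t,z)$, and the limit is a solution.
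\end{proof}

\section{Construction of the Gibbs states}\label{S:5}

Let $\lambda_0<\lambda_1<\cdots$ be the eigenvalues of $L$ on $L^2_+(\T_\ell)$, with orthonormal eigenvectors $f_n$. By \eqref{flat}, the eigenpairs of $L^\flat$ are $(\nu_0,g_0)=(0,1)$ and $(\nu_n,g_n)=(\lambda_{n-1}+h,Sf_{n-1})$. The gaps are $\gamma_n=\lambda_n-\nu_n\geq0$, and we write $s_n=\sum_{k\geq n}\gamma_k$. The perturbation determinant is
\begin{equation}\label{det}
1-\lan q,(L-z)^{-1}q\ran=\prod_{n\geq0}\frac{\nu_n-z}{\lambda_n-z}.
\end{equation}
Define $a_n,b_n>0$ by
\[
a_n^2=\prod_{p\neq n}\frac{\nu_p-\lambda_n}{\lambda_p-\lambda_n},\qquad b_n^2=\prod_{p\neq n}\frac{\lambda_p-\nu_n}{\nu_p-\nu_n}.
\]
Both squares lie between $e^{-s_0/h}$ and $e^{s_0/h}$. The following is the analogue of the G\'erard--Kappeler coordinates \cite{GK}, rescaled to period $\ell$.

\begin{proposition}[Badreddine, {\cite[Theorems 1.1 and 1.2]{B2}}]\label{P:Birk}
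The eigenvectors can be normalized so that $\lan g_n,f_n\ran>0$. The numbers $\zeta_n=\lan f_n,q\ran/a_n$ then satisfy $|\zeta_n|^2=\gamma_n$, and $q\mapsto\zeta$ is a norm-preserving homeomorphism of $L^2_+(\T_\ell)$ onto $\ell^2$. The flow \eqref{CCM} rotates each $\zeta_n$ at a rate that depends only on the gaps.
\end{proposition}

The residues of the reciprocal of \eqref{det} give $|\lan g_n,q\ran|^2=\gamma_nb_n^2$. Moreover, $(\lambda_m-\nu_n)\lan g_n,f_m\ran=\lan g_n,q\ran\lan q,f_m\ran$ by \eqref{flat}. Hence $W_{nm}:=\lan g_n,f_m\ran$ is given by
\begin{equation}\label{W}
W_{nn}=a_nb_n,\qquad W_{nm}=a_mb_n\frac{\zeta_n\bar\zeta_m}{\lambda_m-\nu_n}\quad(m\neq n),
\end{equation}
where $|\lambda_m-\nu_n|\geq h$. In the basis $f_n$, the objects $q$, $\lan1,\cdot\ran$, and $S^*$ are represented by $\mathsf x_m=a_m\zeta_m$, $\mathsf y_m=W_{0m}$, and $\mathsf M_{nm}=W_{n+1,m}$. Thus
\begin{equation}\label{inverse}
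\widehat q(k)=\mathsf y\,\mathsf M^k\mathsf x\qtq{and}q(t,z)=\mathsf y\,(1-wV_h\mathsf M)^{-1}\mathsf x .
\end{equation}

For $q\in\Mc_N$, the space $\mathcal V_N=\operatorname{span}\{f_0,\dots,f_N\}$ contains $q$ and is invariant under $S^*$, which has spectral radius less than one there. So \eqref{inverse} parametrizes $\Mc_N$ by a smooth map from $\C^{N+1}$ into $H^\infty_+$.

We next identify the Liouville measure. Recall from \cite{KMV} that $\omega$ is closed and that the vector field $X$ of a Hamiltonian $B$ is defined by $dB=\omega(\cdot,X)$.

\begin{lemma}\label{L:Liouville}
On $\Mc_N$, the Hamiltonian $\frac\ell2\gamma_n$, $n\leq N$, generates the rotation $\zeta_n\mapsto e^{-is}\zeta_n$. The form $\omega$ is nondegenerate on $\Mc_N$ and invariant under these rotations, and $\omega^{N+1}$ is a constant multiple of Lebesgue measure on $\C^{N+1}$.
\end{lemma}

\begin{proof}
The Hamiltonian $\frac\ell2s_0=\frac12\int|q|^2$ generates $q\mapsto e^{-is}q$, which rotates all $\zeta_m$. Now fix $n\geq1$ and rotate those $\zeta_m$ with $m\geq n$. By \eqref{W}, this has the same effect on \eqref{inverse} as multiplying row $n-1$ of $\mathsf M$ by $e^{-is}$. The resulting vector field is
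\[
y=-ig_nC_+(\bar g_nq)=-i|g_n|^2q+ig_n\bar c,\qquad c:=C_>(\bar qg_n).
\]
The eigenvalue equation $Dg_n+qc=\nu_ng_n$ gives $(|g_n|^2)'=2\Re(ig_n\bar q\bar c)=2\Re(\bar qy)$. Thus $\theta_y=|g_n|^2-1$, and for $p\in L^2_+$,
\[
\omega(p,y)=\ell\Re\lan p,q-g_n\bar c\ran=\tfrac\ell2\,d\bigl(\|q\|^2-\nu_n\bigr)(p)=\tfrac\ell2\,ds_n(p).
\]
Taking differences proves the first claim, and with it the invariance of $\omega$.

Where all $\zeta_n=\sqrt{\gamma_n}e^{i\varphi_n}$ are nonzero, it follows that $\omega=-\frac\ell2\sum d\gamma_n\wedge d\varphi_n$ plus terms involving only the $d\gamma_n$. The latter do not contribute to $\omega^{N+1}$. The remaining claims follow by continuity.
\end{proof}

So $\mu_{\ell,N}$ is the measure on the sphere $|\zeta|^2=\varrho$ in $\C^{N+1}$ whose density is proportional to $e^{-\beta H}$. Expanding \eqref{det} at infinity gives, on this sphere,
\begin{gather*}
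\lan q,Lq\ran=\varrho^2+\sum_{n\geq1}nh\gamma_n,\\
\|Lq\|^2=3\varrho\lan q,Lq\ran-2\varrho^3+\sum_{n\geq1}\bigl(n^2h^2\gamma_n-hs_n^2\bigr).
\end{gather*}
Therefore
\begin{equation}\label{H}
H=\text{const}+\pi\sum_{n\geq1}\bigl[(n^2h+(3\varrho-v)n)\gamma_n-s_n^2\bigr].
\end{equation}
Translations, phase rotations, and the flow all act by rotating the $\zeta_n$ through angles that depend only on the gaps. So they preserve $\mu_{\ell,N}$.

\begin{proof}[Proof of Theorem~\ref{T:inv}, except for the final assertion]
Use $\gamma_1,\dots,\gamma_N$ as coordinates on the simplex $\sum\gamma_n=\varrho$. By \eqref{H}, we have $\partial H/\partial\gamma_k\geq\pi k(kh-v)$. Thus if $kh\geq2|v|$, then conditionally on the other coordinates, $\gamma_k$ is stochastically dominated by an exponential variable of rate $\pi\beta k^2h/2$. In particular,
\begin{equation}\label{tail}
\E\gamma_k\lesssim(k^2h)^{-1}\qtq{for}k\geq1\text{ with }kh\geq2|v| .
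\end{equation}

By \eqref{det}, $\Kc_\Lambda=\varrho-\Lambda(1-e^{-I})$, where $I=\sum_n\int_{\nu_n}^{\lambda_n}\frac{d\lambda}{\lambda+\Lambda}\leq\frac\varrho\Lambda$. As $\lambda_n\leq nh+\varrho$,
\[
\E\,\Kc_\Lambda\leq\frac{\varrho^2}{2\Lambda}+\sum_n\min\Bigl(1,\frac{nh+\varrho}\Lambda\Bigr)\E\gamma_n\lesssim\frac{\log\Lambda}\Lambda\qtq{for}\Lambda\geq2 .
\]
Lemma~\ref{L:compact} now gives precompactness. Invariance of the limits follows from Theorem~\ref{T:GWP}(ii).

The proof of Lemma~\ref{L:compact} also gives $\E\|q-e^{-yD}q\|_\Hc^2\lesssim y\log\frac1y$ for small $y$, and this passes to the limit. So the spectral measure of a Gibbs state has moments of every order less than one, which yields the regularity claim.
\end{proof}

\section{Local boosts}\label{S:6}

Let $\phi$ be a real trigonometric polynomial on $\T_\ell$ with mean zero and frequencies in $[-1,1]$. For smooth $q$, the operator $L^\flat$ is invertible on functions of mean zero. Define
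\begin{equation}\label{eta}
\eta_+=(L^\flat)^{-1}D\phi_+,\qquad\eta=2\Re\eta_+,\qquad\se=C_>(\bar q\eta_+),\qquad X=-iT_\eta q .
\end{equation}
We regard $X$ as a vector field and write $XA$ for the derivative of $A$ along it. As $L^\flat\geq D$,
\begin{equation}\label{energy}
\ell\lan\eta_+,L^\flat\eta_+\ran=\|\eta_+\|_{\dot H^{1/2}}^2+\|\se\|_{L^2}^2\leq\|\phi\|_{\dot H^{1/2}}^2 .
\end{equation}

\begin{lemma}\label{L:X}
The vector field $X$ is generated by $B=\frac12\int_0^\ell\phi|q|^2$. With $\theta=\eta-\phi$,
\begin{equation}\label{XL}
T_\eta q=\eta q-\bar\se,\qquad X|q|^2=\theta',\qquad XL=-i[T_\eta,L]-T_{\phi'} .
\end{equation}
Moreover, $XH=-J$, where
\[
J:=\int_0^\ell\phi'\bigl(\Re(\bar qLq)-\tfrac v2|q|^2\bigr)\,dx .
\]
\end{lemma}

\begin{proof}
The first identity in \eqref{XL} is immediate. The definition of $\eta_+$ says that $\theta_+'=-iq\se$. So $2\Re(\bar qX)=2\Re(-iq\se)=\theta'$, which is the second identity. It gives $\theta_X=\theta$, whence $i(X+iT_{\theta_X}q)=T_\phi q$ and $\omega(\cdot,X)=dB$.

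On all of $L^2(\T_\ell)$, the operator $L$ commutes with $C_+$ and
\[
XL=-i[\eta,L]-\eta'+i\bar\se C_+\bar q-iqC_+\se .
\]
When compressed to $L^2_+$, the last two terms sum to $T_{\theta'}$. This proves the third identity.

After conjugation by $e^{i\eps T_\eta}$, therefore, $q$ is stationary and $L$ moves with velocity $-T_{\phi'}$. The formula for $XH$ follows.
\end{proof}

The field $X$ is not tangent to $\Mc_N$. The next proposition shows that the defect is negligible, and so yields the classical KMS identity for $B$.

\begin{proposition}\label{P:KMS}
There is a vector field $Y$ along $\Mc_N$ so that under $\mu_{\ell,N}$,
\begin{equation}\label{KMS}
\E[(X-Y)A]=-\beta\,\E[AJ]
\end{equation}
for every $C^1$ function $A$ on $H^2_+(\T_\ell)$. If $\psi$ is a trigonometric polynomial with frequencies in $[-1,1]$, then
\begin{gather*}
\E\sup_{t\in\R,\ \Im z\geq y}|Yq(t,z)|\leq C_\ell(1+y^{-2})\|\phi'\|_{L^\infty}N^{-1},\\
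\E\Bigl|Y\int_0^\ell\psi|q|^2\Bigr|\leq C_\ell\|\psi\|_{L^\infty}\|\phi'\|_{L^\infty}N^{-1},\qquad\E|YJ|\leq C_\ell\|\phi'\|_{L^\infty}^2N^{-1/2}.
\end{gather*}
\end{proposition}

\begin{proof}
Let $q\in\Mc_N$ and $N'=N+\lfloor1/h\rfloor$. We first show that $X$ is tangent to $\Mc_{N'}$. As $f_{n+1}=Sf_n$ for $n\geq N$, we have $S^j\mathcal V_N\subset\mathcal V_{N+j}$, and so $T_{\phi'}\mathcal V_N\subset\mathcal V_{N'}$. By \eqref{XL} and first-order perturbation theory,
\begin{equation}\label{normal}
X\lan f_n,q\ran=\lan f_n,T_{\phi'}(L-\lambda_n)^{-1}q\ran\qtq{for}n>N .
\end{equation}
This vanishes when $n>N'$. So the projection of $q^\eps=q+\eps X$ onto its eigenvectors of index greater than $N'$ is $O(\eps^2)$; that is, $s_{N'+1}(q^\eps)=O(\eps^4)$. In particular, $\zeta_0(q^\eps),\dots,\zeta_{N'}(q^\eps)$ are differentiable at $\eps=0$.

By \eqref{W}, setting the other coordinates of $q^\eps$ to zero changes $\mathsf x$ and the first $N'+1$ columns of $W$ by $O(\eps^2)$ in $\ell^2$. By \eqref{inverse}, it changes each Fourier coefficient by $O(\eps^2)$. This proves tangency.

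Let $Y$ be the component of $X$ in the coordinates $\zeta_{N+1},\dots,\zeta_{N'}$. Reversing the signs of these coordinates preserves $\omega$, fixes $\Mc_N$, and reverses $Y$. So $Y$ is $\omega$-orthogonal to $\Mc_N$, and $X-Y$ is the Hamiltonian vector field of $B|_{\Mc_N}$. By Lemma~\ref{L:Liouville}, it preserves Lebesgue measure.

All gaps are stationary along $Y$. Thus $X-Y$ is tangent to the spheres and $(X-Y)H=-J$. Integration by parts gives \eqref{KMS}.

In the rest of the proof, constants depend on $\ell$. Let $|Y|$ be the Euclidean length of $Y$ in the coordinates $\zeta$. By \eqref{normal} and \eqref{tail},
\[
\E|Y|^2\lesssim\|\phi'\|_{L^\infty}^2\sum_{m\leq N}\frac{\E\gamma_m}{(N+1-m)^2}\lesssim\|\phi'\|_{L^\infty}^2N^{-2}\qtq{and}\E\|Lq\|^2\lesssim N .
\]
By \eqref{W}, the derivatives of $\mathsf x$, $\mathsf y$, and $\mathsf M$ along $Y$ have norm $O(|Y|)$, while the diagonal matrices of $L$ and $V_h$ are stationary. The first estimate now follows from \eqref{inverse}. The second follows because $T_\psi$ is a polynomial in $\mathsf M$ plus a polynomial in $\mathsf M^*$.

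Lastly, $J=\ell\Re\lan T_{\phi'}q,(L-\frac v2)q\ran$, and $\|LT_{\phi'}q\|\lesssim\|\phi'\|_{L^\infty}(1+\|Lq\|)$ by \eqref{flat}. Hence $|YJ|\lesssim\|\phi'\|_{L^\infty}|Y|(1+\|Lq\|)$, which gives the third estimate.
\end{proof}

From now on we fix a Gibbs state $\mu=\lim\mu_j$, where $\mu_j=\mu_{\ell_j,N_j}$, and write $\E_j$ for expectation under $\mu_j$. By the order of the limits, we may assume that $C_{\ell_j}N_j^{-1/2}\to0$. Then $Y$ contributes $o(1)$ to each application of \eqref{KMS} below.

We will always obtain $\phi$ from a fixed real function $\varphi$ with $\widehat\varphi\in C_c^\infty(-1,1)$, by periodizing and subtracting the mean. The next lemma says that slowly varying boosts cost little energy.

\begin{lemma}\label{L:J}
We have $\limsup_j\E_jJ^2\lesssim\|\varphi'\|_{L^2}\bigl(\|\varphi'\|_{L^2}+\|\varphi\|_{\dot H^{1/2}}\bigr)$.
\end{lemma}

\begin{proof}
By \eqref{KMS}, $\beta\E_jJ^2=-\E_j[XJ]+o(1)$. We have
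\[
J=\int_0^\ell\phi'\Bigl(\Im(\bar qq')+\tfrac12|q|^4+\tfrac{\varrho-v}2|q|^2\Bigr)dx .
\]
The part $-i\eta q$ of $X$ changes the first term by $-\int\phi'\eta'|q|^2$. The second term changes by $\int\phi'\theta'|q|^2$. Including the remaining contributions gives
\[
XJ=-\int_0^\ell(\phi')^2|q|^2-\Re\int_0^\ell\se\,\bigl(2\phi'q'+\phi''q+i(\varrho-v)\phi'q\bigr).
\]
As $\se$ has positive frequencies, only frequencies of $q$ in $[0,1]$ contribute to the last integral. The lemma follows from \eqref{energy}, Cauchy--Schwarz, and stationarity.
\end{proof}

\begin{proof}[Proof of the final assertion of Theorem~\ref{T:inv}]
Choose $\varphi\neq0$ with $\widehat\varphi$ vanishing near zero, and $z\in\C_+$ with $\varphi_+'(z)\neq0$. Let
\[
I=2\int_0^\ell\Im(\phi_+)|q|^2=2\int_\R\Im(\varphi_+)|q|^2 ,
\]
which is a continuous function on $\Hc$. Using $\phi_+=\eta_+-\theta_+$ and $D\theta_+=-q\se$, we get
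\[
XI=2\Re\int_0^\ell\bar\phi_+q\se=2\|\se\|_{L^2}^2+2\|\theta_+\|_{\dot H^{1/2}}^2 .
\]
On the other hand, $C_+'(\bar q\phi_+)(z)=\se'(z)-C_+'\bigl(\bar q(\theta_+-\theta_+(z))\bigr)(z)$. By \eqref{Garsia} and Harnack's inequality, $\Pi_z|\theta_+-\theta_+(z)|^2\lesssim_z\|\theta_+\|_{\dot H^{1/2}}^2$. Thus
\[
|C_+'(\bar q\phi_+)(z)|^2\lesssim_z(1+\|q\|_\Hc^2)\,XI .
\]
We apply \eqref{KMS} with $A=\delta\arctan(I/\delta)$. Lemma~\ref{L:J} and Fatou's lemma yield
\[
\int\frac{|C_+'(\bar q\varphi_+)(z)|^2}{(1+\|q\|_\Hc^2)(1+I^2/\delta^2)}\,d\mu\lesssim\delta .
\]
If $q\equiv c$, then $I=0$ and $C_+'(\bar q\varphi_+)(z)=\bar c\varphi_+'(z)$. Sending $\delta\to0$ shows that the nonzero constants form a null set.
\end{proof}

\section{Mixing}\label{S:7}

We begin by computing the effect of a local boost at later times. Let $\eta_+(t)=U(t)\eta_+$, which has mean zero. Define $\eta(t)$ and $\se(t)$ from $\eta_+(t)$ and $q(t)$ as in \eqref{eta}. Since $U$ intertwines the operators $L^\flat$, the bound \eqref{energy} holds at all times. The first identity in \eqref{XL} persists too, and
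\begin{equation}\label{eta dot}
\partial_t\eta_+=i\eta_+''-2q\,\se' .
\end{equation}

\begin{proposition}\label{P:var}
For smooth periodic $q$, and with $u_z,r_z$ as in Lemma~\ref{L:ur},
\begin{equation}\label{var}
X\bigl[q(t,z)\bigr]=-i\bigl(T_{\eta(t)}q(t)\bigr)(z)+2t\,\lan u_z,\phi'r_z\ran_\R .
\end{equation}
\end{proposition}

\begin{proof}
We differentiate $q(t,z)=\lan1,\Rc q\ran$ after conjugating everything by $e^{i\eps T_\eta}$. In this frame $q$ is stationary, and the other objects have velocities
\[
\delta L=-T_{\phi'},\qquad\delta1=i\eta_+,\qquad\delta S^*=i[T_\eta,S^*]=-i(S^*\eta_+)\lan1,\cdot\ran .
\]
The second of these contributes
\[
-i\lan\eta_+,\Rc q\ran=-iC_+\bigl(\overline{\eta_+(t)}\,q(t)\bigr)(z).
\]
The third contributes $-i\lan1,(\Rc-1)\eta_+\ran\,q(t,z)=-i\eta_+(t,z)q(t,z)$. Together they give the first term in \eqref{var}.

By Duhamel's formula, $\delta V_h=2it\int_0^hV_\theta T_{\phi'}V_\theta^{-1}\,d\theta\;V_h$. This contributes
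\[
2it\int_0^h\bigl\lan V_\theta^{-1}\Rc^*1,\,T_{\phi'}V_\theta^{-1}(\Rc-1)q\bigr\ran\,d\theta ,
\]
which equals $2t\lan u_z,\phi'r_z\ran_\R$ by \eqref{fibers}.
\end{proof}

A \emph{cylinder function} is a $C_c^\infty$ function of finitely many values $q(z_k)$, $z_k\in\C_+$. A function $F$ has \emph{charge} $n$ if $F(e^{is}q)=e^{ins}F(q)$, and is \emph{neutral} if $n=0$. We fix a countable family of cylinder functions of definite charge whose span is dense in $L^2$ of every probability measure on $\Hc$.

We write $F_t=F\circ\Phi_t$. The derivatives of a cylinder function along translations and along \eqref{CCMz} are denoted $\partial F$ and $\dot F$. They are continuous on $\Hc$, with $|\partial F|\lesssim\|q\|_\Hc$ and $|\dot F|\lesssim1+\|q\|_\Hc^2$.

Let $T$ be large and put $K=T^{1/20}$. Fix real $\varphi_1,\varphi_2$ with Fourier transforms in $C_c^\infty(-1,1)$, such that $\varphi_1'(0)=1$, $\varphi_2$ is even, and $\varphi_2''(0)=1$. We use two profiles:
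\[
\text{the \emph{boost} }\ \varphi(x)=K\varphi_1\bigl(\tfrac x{KT}\bigr),\qquad\text{the \emph{lens} }\ \varphi(x)=K^2\varphi_2\bigl(\tfrac x{KT}\bigr).
\]
The boost will produce spatial translation and the lens will produce time translation. In both cases, Lemma~\ref{L:J} gives
\begin{equation}\label{sizes}
\|\varphi\|_{\dot H^{1/2}}\lesssim K^2\qtq{and}\limsup_j\E_jJ^2\lesssim T^{-1/4}.
\end{equation}

Let $\Av Z=\frac1{2T}\int_{-T}^TZ(\tau_aq)\,da$, where the integrand may also depend explicitly on $a$. With $y_*=T^{2/3}$, set
\[
\mathcal W=1+\Av\Bigl[\|q\|_\Hc^2+\|q(t)\|_\Hc^2+\frac1t\int_0^t|q(s,iy_*)|^2\,ds\Bigr].
\]

\begin{proposition}\label{P:path}
Let $F,G$ be cylinder functions of opposite charges and let $A=\Av[F_tG]$. The following hold for all $q\in H^\infty_+(\T_\ell)$, once $\ell$ is large in terms of $T$. For the boost and $T\leq|t|\leq2T$,
\begin{equation}\label{boost}
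\bigl|XA-\tfrac{2t}T\Av[(\partial F)_tG]\bigr|\lesssim K^{-1}\mathcal W .
\end{equation}
For the lens, $t=T$, and any integer $m\geq1$,
\begin{equation}\label{lens}
\bigl|XA-\Av\bigl[2(\dot F)_tG+\tfrac{2a}T(\partial F)_tG\bigr]\bigr|\lesssim K^{-1}\mathcal W+\Av\bigl[\Delta_{m,K}(q(t))\bigr].
\end{equation}
Here $\Delta_{m,K}$ is continuous and neutral, $0\leq\Delta_{m,K}\lesssim1+\|q\|_\Hc^2$, and $\lim_m\lim_K\Delta_{m,K}=0$ pointwise. The implicit constants depend only on $F$ and $G$.
\end{proposition}

\begin{proof}
We apply \eqref{var} at the points $z+a$, where $z$ is one of the $z_k$ and $|a|\leq T$. The time is $s=t$ for $F$ and $s=0$ for $G$. As $F$ and $G$ are compactly supported, we may assume that $|q(s,z+a)|\lesssim1$.

We first treat the phase term. Let $\vartheta(a)=\eta(0,a+iy_*)$, which is real. If $(T_{\eta(s)}q(s))(z+a)$ were equal to $\vartheta(a)q(s,z+a)$, then its contributions to $F_t$ and $G$ would cancel, because the charges are opposite. By \eqref{XL}, the difference between the two is at most a multiple of
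\begin{equation}\label{phase}
\bigl(\Pi_{z+a}|\eta(s)-\eta(s,z+a)|^2\bigr)^{\frac12}\|\tau_aq(s)\|_\Hc+|\se(s,z+a)|+|\eta(s,z+a)-\vartheta(a)| .
\end{equation}
By \eqref{Garsia} and \eqref{energy}, the first two terms have average $O(K^2T^{-1/2}\mathcal W)$. Replacing $z$ by $iy_*$ in the third costs $O(K^2y_*^{1/2}T^{-1/2})$ on average.

What remains is the change of $\eta$ in time at height $y_*$. By \eqref{energy},
\[
\|\eta_+''(\cdot+iy_*)\|_{L^2}\lesssim K^2y_*^{-3/2}\qtq{and}\|\se'(\cdot+iy_*)\|_{L^2}\lesssim K^2y_*^{-1}.
\]
So \eqref{eta dot} bounds the average of $|\eta(t,a+iy_*)-\vartheta(a)|$ by $O(K^2T^{1/2}y_*^{-1}\mathcal W)$. Altogether, the phase term contributes $O(K^2T^{-1/6}\mathcal W)=O(K^{-1}\mathcal W)$.

We turn to the last term in \eqref{var}. Write $u=u_{z+a}$, $r=r_{z+a}$, and $\varpi(x)=\min(1,\frac{|x|}{KT})$. By \eqref{ur},
\begin{equation}\label{xu}
xu=(\bar z+a)u+\tfrac i{2\pi}-2tLu,\qtq{so}\|\varpi u\|_{L^2}\lesssim K^{-1}\bigl(1+\|Lu\|_{L^2}\bigr).
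\end{equation}
Also, $\|Lu\|_{L^2}+\|r\|_{L^2}\lesssim1+\|\tau_aq(t)\|_\Hc$ by \eqref{ur bound}. For the boost, $|T\phi'-1|\lesssim\varpi+K^{-1}$ on $\R$. Thus \eqref{ur pair} gives
\[
2t\lan u,\phi'r\ran_\R=\tfrac{2t}Tq'(t,z+a)+O\bigl(K^{-1}(1+\|\tau_aq(t)\|_\Hc^2)\bigr),
\]
and \eqref{boost} follows.

For the lens, $T^2\phi'(x)=x\,n(x)$, where $|n-1|\lesssim\varpi+K^{-1}$ and $|n|\lesssim\min(1,\frac{KT}{|x|})$. By \eqref{xu},
\[
2T\lan u,\phi'r\ran_\R=\tfrac{2(z+a)}T\lan u,nr\ran_\R-4\lan Lu,nr\ran_\R+O\bigl(T^{-1}\|n\|_{L^2}\|r\|_{L^2}\bigr).
\]
Replacing $n$ by one and using \eqref{ur pair} produces $\frac{2a}Tq'+2\partial_tq$. The errors are as before, with the addition of $\|Lu\|_{L^2}\|\varpi r\|_{L^2}$.

To bound this, choose a dense sequence $w_i$ in $\C_+$. Let $d_m(q)$ be the maximum over $k$ of the $L^2$-distance from $\frac{q-q(z_k)}{x-z_k}$ to the set $\{\sum_{i\leq m}c_ik_{w_i}:|c_i|\leq m\}$. Then $d_m$ is continuous and neutral, and decreases to zero pointwise. Applying \eqref{xu} and \eqref{ur bound} at the points $w_i+a$ gives
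\[
\|\varpi r\|_{L^2}\leq d_m(\tau_aq(t))+C_mK^{-1}\bigl(1+\|\tau_aq(t)\|_\Hc^2\bigr).
\]
So \eqref{lens} holds with
\[
\Delta_{m,K}=(1+\|q\|_\Hc)\min\bigl\{\|q\|_\Hc,\ d_m(q)+C_mK^{-1}(1+\|q\|_\Hc^2)\bigr\}. \qedhere
\]
\end{proof}

We now pass to infinite volume. Let $\Ic$ be the $\sigma$-algebra of translation-invariant sets, and let $\Ic_0\subset\Ic$ consist of those that are also invariant under phase rotation. Then $\E[Z|\Ic]=\int Z\,d\mu^q$, where $\mu^q$ is the pure phase of $q$. By the ergodic theorem, $\E[Z|\Ic]=\E[Z|\Ic_0]$ when $Z$ is neutral. Almost surely $\mu^q\in\Sf$, so Theorem~\ref{T:GWP} applies to it.

\begin{proposition}\label{P:decay}
Let $F,G$ be cylinder functions of opposite charges. Then
\begin{align}
\int(\partial F)_t\,G\,d\mu^q&\to0&&\text{almost surely, as $|t|\to\infty$ through rationals},\label{decay1}\\
\int(\dot F)_t\,G\,d\mu^q&\to0&&\text{in $L^1(\mu)$, as $t\to+\infty$}.\label{decay2}
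\end{align}
\end{proposition}

\begin{proof}
Fix $T$ and one of the two profiles. Write \eqref{boost} or \eqref{lens} as $|XA-A'|\leq\mathcal Z$. Realize $\mu_j\to\mu$ by random variables $q_j\to q$. By Theorem~\ref{T:GWP}(ii), the quantities $A'$ and $\mathcal Z$ converge in $L^1(d\PP)$, while $A$ converges boundedly in probability.

Along a subsequence, $J(q_j)$ converges weakly in $L^2(d\PP)$. Let $J_T$ be the conditional expectation of the limit given $q$. It does not depend on $t$, and $\|J_T\|_{L^2(\mu)}\lesssim T^{-1/8}$ by \eqref{sizes}.

Let $\Theta_0$ be a neutral cylinder function and put $\Theta_R=\frac1{2R}\int_{-R}^R\Theta_0\circ\tau_a\,da$. Using \eqref{phase} with $s=0$ and $\vartheta(a)=\eta(a+i)$, we get $\E_j|X\Theta_R|\lesssim K^2R^{-1/2}$ for large $j$. Applying \eqref{KMS} to $\Theta_RA$ and sending $j\to\infty$ therefore gives
\[
\bigl|\E[\Theta_R(A'+\beta AJ_T)]\bigr|\leq\E[|\Theta_R|\mathcal Z]+O(K^2R^{-1/2}).
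\]
As $R\to\infty$, we have $\Theta_R\to\E[\Theta_0|\Ic_0]$ boundedly and almost surely. Any bounded $\Ic_0$-measurable function $\Theta$ is a limit in measure of uniformly bounded neutral cylinder functions. So the inequality holds for every such $\Theta$, without the error term. This means that
\begin{equation}\label{cond}
\bigl|\E[A'|\Ic_0]\bigr|\lesssim\E\bigl[|J_T|+\mathcal Z\,\big|\,\Ic_0\bigr]\quad\text{almost surely}.
\end{equation}

Conservation of the mass density in each pure phase gives $\E[\mathcal W|\Ic_0]\leq1+3\varrho(\mu^q)$. Thus for the boost and rational $t$ with $T\leq|t|\leq2T$,
\[
\Bigl|\int(\partial F)_tG\,d\mu^q\Bigr|\lesssim\E[|J_T|\,|\Ic_0]+T^{-1/20}\bigl(1+\varrho(\mu^q)\bigr).
\]
The first term on the right is almost surely summable over dyadic $T$. This proves \eqref{decay1}.

For the lens, the term that is odd in $a$ has conditional expectation zero. By the invariance of $\mu$, integrating \eqref{cond} gives
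\[
\E\Bigl|\int(\dot F)_TG\,d\mu^q\Bigr|\lesssim T^{-1/20}+\int\Delta_{m,K}\,d\mu .
\]
Sending $T\to\infty$ and then $m\to\infty$ proves \eqref{decay2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mix}]
We first show that the pure phases are invariant. Let $F$ be a cylinder function of charge $n$ and let $Z=\E[\dot F|\Ic]$. As $\Phi_t$ commutes with translations, $\E[(\dot F)_t|\Ic]=Z_t$.

The law of $(\dot F)_t$ does not depend on $t$, so \eqref{decay2} extends to every bounded $G$ of charge $-n$. Choosing $G=1_{Z\neq0}\bar Z/|Z|$, which is $\Ic$-measurable, gives $\E[|Z_t|1_{Z\neq0}]\to0$. By the ergodic theorem for $\Phi_t$, the time averages of $|Z_t|$ converge to a function that is positive almost everywhere on $\{Z\neq0\}$. Hence $Z=0$.

Since $F_t-F=\int_0^t(\dot F)_s\,ds$, we deduce that $\int F_t\,d\mu^q=\int F\,d\mu^q$ almost surely. Applying this to our countable family and to rational $t$, and using continuity in time, shows that almost every $\mu^q$ is invariant.

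Now fix an invariant pure phase $\mu_*\in\Sf$ for which \eqref{decay1} holds throughout our countable family. By continuity, the limit holds along real $t$. Let $\bar\mu_*$ be the average of $\mu_*$ over phase rotations. The integral $\int(\partial F)_tG\,d\bar\mu_*$ agrees with that in \eqref{decay1} if the charges are opposite, and vanishes otherwise. So $(\partial F)_t\rightharpoonup0$ in $L^2(\bar\mu_*)$.

The same is true in $L^2(\mu_*)$. Indeed, let $G$ have any charge and put $C(t)=\int(\partial F)_tG\,d\mu_*$. Suppose that $C(t_0)\neq0$, and let $\Theta$ be the limit of the spatial averages of $(\partial F)_{t_0}G$. Then $\Theta$ has the same charge as this product and equals $C(t_0)$ almost surely under $\mu_*$. Consequently,
\[
\overline{C(t_0)}\,C(t)=\int(\partial F)_t\,G\,\bar\Theta\,d\bar\mu_*\to0 .
\]

Integrating over translations, we find that $(F-F\circ\tau_a)_t\rightharpoonup0$ in $L^2(\mu_*)$ for every $a$. As $\mu_*$ is ergodic under translations, the functions $F-F\circ\tau_a$ span a dense subspace of the orthogonal complement of the constants. The flow acts unitarily on $L^2(\mu_*)$, so $F_t\rightharpoonup\int F\,d\mu_*$ for every $F\in L^2(\mu_*)$.
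\end{proof}

\end{document}
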